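\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Eg}{\mathsf E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cc}{\mathsf c}
\newcommand{\one}{\mathbf 1}
\newcommand{\avg}[1]{\langle #1\rangle}
\DeclareMathOperator{\ent}{Ent}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\He}{Hess}

\title{The log-Sobolev constant of the sinh-Gordon model\\ at all couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
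\maketitle

\begin{abstract}
We determine the log-Sobolev constant of the two-dimensional lattice sinh-Gordon model up to a universal factor, for every value of the charge $b$, the coupling constant, the mesh and the volume.
With the standard counterterm, the constant stays positive in the continuum limit exactly when $b<1$, and it is then of order $((1-b)\mu)^{1/(1+b^2)}$ in large volume. The uniform inequality was known for $b^2<1/2$.
The formula also covers the window around $b=1$ and gives the counterterms that restore the inequality for $b\geq1$.
The inequality holds in the stronger form satisfied by a massive free field, uniformly in the external field, the boundary condition, and the magnetisation if this is fixed.

The proof combines the Ding--Song--Sun inequality with a Simon--Lieb bound that involves a single Gaussian mode. This mode is controlled by an estimate for the partition function of a logarithmically correlated field that is uniform in the temperature.
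\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The paper is in two parts. Section~\ref{sec:LSI} states a formula for the log-Sobolev constant of the sinh-Gordon model and reduces it to an estimate on Gaussian fields. Section~\ref{sec:Z} proves that estimate and makes no use of the sinh-Gordon measure.

The sinh-Gordon model is the massless free field in two dimensions with interaction $\cosh(2b\varphi)$. The interaction is convex, but the counterterm sends its minimal curvature to zero with the mesh, so the Bakry--\'Emery criterion gives no uniform bound.
Abdelghani, Bauerschmidt, Bodineau and Dagallier \cite{ABBD} proved a log-Sobolev inequality that is uniform in the mesh and the volume for $b^2<1/2$, and they expect it to hold for $b^2<1$.
That range had been reached for the hierarchical model by Abdelghani, Bauerschmidt, Hofstetter and Zeitouni \cite{ABHZ}.
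For $b\geq1$ even the definition of the model is debated in physics \cite{KLM,BL}.
Other probabilistic work concerns the cylinder \cite{GGV} and the free energy \cite{BOW}. For log-Sobolev inequalities for the massive sine-Gordon model see \cite{BB,Radu}.

We prove the inequality expected in \cite{ABBD} and show that its range $b<1$ cannot be enlarged. Both facts are cases of one two-sided estimate, Theorem~\ref{thm:main}, which has no restriction on the parameters and whose constants depend on none of them. In particular $b$ may tend to $0$, $1$ or $\infty$ with the mesh at any rate.

As in \cite{BD1,BD2,ABBD}, the log-Sobolev constant is related to a susceptibility through the Ding--Song--Sun (DSS) inequality \cite{DSS}. We use its extension to potentials in the Griffiths--Hurst--Sherman class, proved in \cite{ABBD2}; see also \cite{Ho}.
Our treatment of the susceptibility is different. In \cite{ABBD} it is expanded in the coupling constant, which requires second moments of the multiplicative chaos. Here we average an inequality of Simon--Lieb type \cite{Simon,Lieb} against the equilibrium measure of a box. What remains is the variance of one real random variable with log-concave law. For $b\geq1/2$, this variance is estimated from the typical size of $\sum_xe^{2b\eta(x)}$ for a free field $\eta$, and no moment of this sum enters.

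For the branching random walk, the typical size is known from the work of Hu and Shi \cite{HS} and A\"id\'ekon and Shi \cite{AS}, and near the critical temperature from that of Alberts and Ortgiese \cite{AO} and Pain \cite{Pain}. Our formula has the form that these papers suggest. Since we need it for Euclidean fields and uniformly in $b$, we give a complete proof.

\section{Log-Sobolev inequality at all couplings}\label{sec:LSI}

\subsection{The log-Sobolev constant and its consequences}

We keep the normalisation of \cite{ABBD}. Let $\Lambda$ be the two-dimensional discrete torus of mesh $\epsilon$ and side $L=N\epsilon$, with $N\geq3$. Write $(f,f')=\epsilon^2\sum_xf(x)f'(x)$ and $A=-\frac1{2\pi}\Delta_\epsilon$, where $\Delta_\epsilon f(x)=\epsilon^{-2}\sum_{y\sim x}(f(y)-f(x))$. For $b>0$ and $\mu_\epsilon>0$ the sinh-Gordon measure is
\begin{equation}\label{e:nu}
\nu(d\varphi)\propto\exp\Big[-\frac12(\varphi,A\varphi)-\frac{\mu_\epsilon}{4b^2}\,\epsilon^2\sum_{x\in\Lambda}\cosh(2b\varphi(x))\Big]\,d\varphi .
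\end{equation}
The standard counterterm is $\mu_\epsilon=\mu\epsilon^{2b^2}$, but we allow any $\mu_\epsilon$. Let $\nabla=(\epsilon^{-2}\partial_{\varphi(x)})_x$. The log-Sobolev constant $\gamma$ is the largest number such that, for all smooth $F>0$,
\begin{equation}
\ent_\nu(F)\leq\frac2\gamma\,\E_\nu\big[(\nabla\sqrt F,\nabla\sqrt F)\big].
\end{equation}
Throughout the paper, the constants in $\lesssim$, $\approx$ and $O(\cdot)$ are \emph{universal}. In particular they do not depend on $b$.

Set $g=\epsilon^2\mu_\epsilon$ and $\hat b=\min(b,1)$. We define a length $\ell=\epsilon\xi$ as follows. If $g\leq e^{-b}$, let $q=1+\frac{\log(1/g)}{1+b}$ and
\begin{equation}\label{e:xi}
\frac1{\xi^2}=
\begin{cases}
\big[g\,(1-b+q^{-1/2})\big]^{1/(1+b^2)}&(b\leq1),\\[3pt]
g^{1/(2b)}\,q^{-3/4}\,(b-1+q^{-1/2})^{-1/b}&(b\geq1).
\end{cases}
\end{equation}
If $g>e^{-b}$, let $\xi=b^{-1}\log(1+b/\sqrt g)$. In this last case $\ell\lesssim\epsilon$; it is included only for completeness.

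\begin{theorem}\label{thm:main}
For all $b$, $\mu_\epsilon$, $\epsilon$ and $L$,
\begin{equation}\label{e:main}
\frac1\gamma\approx\bigg[\frac L{\hat b}\log\Big(1+\frac{\hat b\,\ell}L\Big)\bigg]^2 .
\end{equation}
In particular $\gamma\gtrsim\ell^{-2}$ in every volume, and $\gamma\approx\ell^{-2}$ if $L\geq\hat b\ell$.
\end{theorem}

\begin{corollary}\label{cor:range}
Let $\mu>0$.
\begin{enumerate}
\item[(i)] If $b<1$ and $\mu_\epsilon=\mu\epsilon^{2b^2}$, then $\gamma\gtrsim((1-b)\mu)^{1/(1+b^2)}$ for all $\epsilon$ and $L$.
\item[(ii)] If $b\geq1$ and $\mu_\epsilon=\mu\epsilon^{2b^2}$, then $\gamma\to0$ as $\epsilon\to0$, uniformly in $L\geq1$.
\item[(iii)] For all $L$ and all $\epsilon\leq\epsilon_0(b,\mu)$,
\begin{align*}
\gamma&\gtrsim\mu^{1/2}&&\text{if $b=1$ and }\mu_\epsilon=\mu\epsilon^2|\log\epsilon|^{1/2},\\
\gamma&\gtrsim\big(\mu/(b-1)^2\big)^{1/(2b)}&&\text{if $b>1$ and }\mu_\epsilon=\mu\epsilon^{4b-2}|\log\epsilon|^{3b/2}.
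\end{align*}
\end{enumerate}
In (i) and (iii) the reverse inequalities hold for $\epsilon\leq\epsilon_0(b,\mu)$ and $L\geq L_0(b,\mu)$.
\end{corollary}

\begin{proof}
In each case $q\approx|\log\epsilon|$ for small $\epsilon$, and we substitute in \eqref{e:xi}. In (i), $\ell^{-2}=[\mu(1-b+q^{-1/2})]^{1/(1+b^2)}$ if $g\leq e^{-b}$, and otherwise $\xi^{-2}\geq g\gtrsim g^{1/(1+b^2)}$.
In (ii), $\ell^{-2}$ is comparable to $\mu^{1/2}|\log\epsilon|^{-1/4}$ for $b=1$, and to $(\mu/(b-1)^2)^{1/(2b)}\epsilon^{(b-1)^2/b}|\log\epsilon|^{-3/4}$ for $b>1$. Thus $\ell\to\infty$, and the right-hand side of \eqref{e:main} increases with $L$. In (iii), $\ell^{-2}$ is comparable to the stated bounds.
\end{proof}

Part (i) extends \cite[Theorem~2.1]{ABBD}, which gives $1/\gamma\leq C(b)(1+\mu^{-1/(1+b^2)})$ for $b^2<1/2$ and $L\geq1$. The factor $1-b$ agrees with the conjectured formula for the mass \cite{FLZZ}, which vanishes like $((1-b)\mu)^{1/(2+2b^2)}$ as $b\uparrow1$.

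The lower bound on $\gamma$ only sees the lowest frequencies. The next theorem gains two derivatives at high frequencies. It is the inequality satisfied by the free field with covariance $(A+\ell^{-2})^{-1}$, up to a universal factor.

\begin{theorem}\label{thm:CM}
Let $u$ be any external field, and let $\nu'$ be one of the following measures:
\begin{enumerate}
\item[(a)] the probability measure proportional to $e^{(u,\varphi)}\nu(d\varphi)$;
\item[(b)] its analogue in a finite subset of $\epsilon\Z^2$, with arbitrary boundary values;
\item[(c)] the measure in (a) conditioned on $\sum_x\varphi(x)=a$, for any $a\in\R$.
\end{enumerate}
Then, for all smooth $F>0$,
\begin{equation}\label{e:CM}
\ent_{\nu'}(F)\lesssim\E_{\nu'}\big[(\nabla\sqrt F,(A+\ell^{-2})^{-1}\nabla\sqrt F)\big].
\end{equation}
In (b), $A$ has Dirichlet boundary conditions. In (c), $\nabla$ is the gradient along the hyperplane.
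\end{theorem}

Case (c) gives the log-Sobolev inequality for the conservative dynamics, with diffusive scaling.

\begin{corollary}
In case (c), $\ent_{\nu'}(F)\lesssim L^2\min(L,\ell)^2\,\E_{\nu'}[(\nabla\sqrt F,-\Delta_\epsilon\nabla\sqrt F)]$.
\end{corollary}

\begin{proof}
On functions of mean zero $A\gtrsim L^{-2}$, so $(A+\ell^{-2})^{-1}\lesssim L^2\min(L,\ell)^2A$.
\end{proof}

\begin{remark}
Take $\epsilon=1$ and $g=e^{-2ab}$ with $a\geq1$, and let $b\to\infty$. Then $\nu$ tends to the free field confined to $[-a,a]$, a model studied in \cite{BEF}. The inequality \eqref{e:CM} and the susceptibility estimate below pass to the limit by dominated convergence. So this model has log-Sobolev constant $\approx a^{-3/4}e^{-a}$ in large volume.
\end{remark}

We do not obtain the exact value of $\gamma$, nor its convergence as $\epsilon\to0$. The proof shows that the ratio of $\gamma$ to the spectral gap lies in $[1/e,1]$. We do not know whether it equals $1$.

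\subsection{Proof of the log-Sobolev inequalities}

By scaling we take $\epsilon=1$ from now on, so that $L=N$ and $\ell=\xi$. Let
\[
V(h)=\frac g{4b^2}\cosh(2bh),\qquad G(x,y)=\E_\nu[\varphi(x)\varphi(y)],\qquad \chi=\sum_yG(0,y).
\]
The main estimate is the following one. It is proved in Section~\ref{sec:chi}.

\begin{proposition}\label{prop:chi}
For all $b$, $g$ and $N$, one has $\chi\approx\big[(N/\hat b)\log(1+\hat b\xi/N)\big]^2$. In particular $\chi\lesssim\xi^2$.
\end{proposition}

We use three correlation inequalities. They concern measures with density proportional to $\exp[-\frac12(\varphi,Q\varphi)-\sum_xV_x(\varphi(x))+(u,\varphi)]$, where the $V_x$ are even and $Q$ is symmetric with $Q_{xy}\leq0$ for $x\neq y$.
\begin{itemize}
\item \emph{FKG} \cite[Chapter~VIII]{SimonBook}. Increasing functions are nonnegatively correlated.
\item \emph{Griffiths} \cite[Chapter~VIII]{SimonBook}. For $u=0$, the two-point function decreases entrywise when an even function that increases on $[0,\infty)$ is added to some $V_x$. In particular it decreases when $g$ grows, when a mass is added, and when spins are set to zero.
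\item \emph{DSS} \cite{ABBD2}. Suppose that $Q>0$ and that each $V_x$ is $C^3$ and unbounded above, with $V_x'$ convex on $[0,\infty)$. Then $\cov(\varphi(x),\varphi(y))$ is largest at $u=0$, among all $u\in\R^\Lambda$.
\end{itemize}
The last inequality applies to $\nu$, with $Q=A+g/2$ and $V_x(h)=V(h)-gh^2/4$.

We also use the Bakry--\'Emery criterion \cite{BGL} and two results from \cite{BrL}. The first is Pr\'ekopa's theorem that marginals of log-concave functions are log-concave. The second is the Brascamp--Lieb inequality $\var F\leq\E[(\nabla F,(\He H)^{-1}\nabla F)]$ for measures proportional to $e^{-H}$ with $\He H>0$. Applied to all exponential tilts, it gives
\begin{equation}\label{e:subG}
\E\,e^{(f,\varphi)}\leq e^{\frac12(f,Q^{-1}f)}\qquad\text{if $H$ is even and }\He H\geq Q>0.
\end{equation}

The next proposition is a form of the entropy conservation argument of Chen and Eldan \cite{CE}, and is close to the Polchinski equation criterion used in \cite{BD1,BD2,ABBD}. The consequence $\gamma\gtrsim1/\chi$ also follows from the general theorem of \cite{OAI}.

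\begin{proposition}\label{prop:ent}
Let $\nu'\propto e^{-H}$ be a probability measure on a Euclidean space, with $H$ smooth and uniformly convex and $\He H\geq A\geq0$. Suppose that the probability measures $\nu'_{s,u}\propto e^{-s|\varphi|^2/2+(u,\varphi)}\nu'$ have covariance at most $\bar\chi\,\mathrm{id}$ for all $s\geq0$ and all $u$. Then, for every $m>0$,
\begin{equation}\label{e:ent}
\ent_{\nu'}(F)\leq2e^{m^2\bar\chi}\,\E_{\nu'}\big[(\nabla\sqrt F,(A+m^2)^{-1}\nabla\sqrt F)\big].
\end{equation}
\end{proposition}

\begin{proof}
By approximation we may assume that $F$, $1/F$ and $\nabla F$ are bounded. Fix $s$, $u$ and $t>\bar\chi$. Let $\varphi$ have law $\nu'_{s,u}$, and let $Y$ be $\varphi$ plus an independent centred Gaussian vector of covariance $t\,\mathrm{id}$. Given $Y=y$, the law of $\varphi$ is $\nu^y=\nu'_{s+1/t,\,u+y/t}$. With $\bar F(y)=\E_{\nu^y}F$,
\[
\ent_{\nu'_{s,u}}(F)=\ent(\bar F(Y))+\E\ent_{\nu^Y}(F).
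\]
The density of $Y$ is $e^{-S}$ with $\He S(y)=t^{-1}-t^{-2}\cov(\nu^y)\geq(t-\bar\chi)/t^2$. Also $\nabla\bar F(y)=t^{-1}\cov_{\nu^y}(F,\varphi)$. By the Bakry--\'Emery criterion,
\[
\ent(\bar F(Y))\leq\frac1{2(t-\bar\chi)}\,\E\big[|\cov_{\nu^Y}(F,\varphi)|^2/\bar F(Y)\big].
\]
All tilts of $\nu^y$ have covariance at most $\bar\chi$. Hence $\log\E_{\nu^y}e^{(f,\varphi-\E_{\nu^y}\varphi)}\leq\bar\chi|f|^2/2$, and the entropy inequality gives
$\cov_{\nu^y}(F,(f,\varphi))\leq\ent_{\nu^y}(F)+\bar F(y)\bar\chi|f|^2/2$.
Optimising over $f$ yields $|\cov_{\nu^y}(F,\varphi)|^2\leq2\bar\chi\bar F(y)\ent_{\nu^y}(F)$. Therefore
\begin{equation}\label{e:step}
\ent_{\nu'_{s,u}}(F)\leq(1-\bar\chi/t)^{-1}\,\E\ent_{\nu^Y}(F),\qquad \nu'_{s,u}=\E\,\nu^Y.
\end{equation}
By the Bakry--\'Emery criterion, each $\nu'_{m^2,u}$ satisfies \eqref{e:ent} with prefactor $2$. Applying \eqref{e:step} $k$ times with $t=k/m^2$ gives \eqref{e:ent} for $\nu'$ with prefactor $2(1-m^2\bar\chi/k)^{-k}$. Let $k\to\infty$.
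\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:CM}]
By the three correlation inequalities, the covariance matrix of $\nu_{s,u}$ lies entrywise between $0$ and $G$. Its norm is therefore at most $\chi$. Proposition~\ref{prop:ent} with $m^2=1/\chi$ gives $1/\gamma\leq e\chi$. The log-Sobolev inequality implies the Poincar\'e inequality, and testing the latter with $\sum_x\varphi(x)$ gives $\chi\leq1/\gamma$. Thus
\[
\chi\leq1/\gamma\leq e\chi,
\]
and Theorem~\ref{thm:main} follows from Proposition~\ref{prop:chi}.

For Theorem~\ref{thm:CM} take $m=1/\xi$. It suffices to check the hypothesis of Proposition~\ref{prop:ent} with $\bar\chi\lesssim\xi^2$. This has just been done in case (a). In case (b) the boundary values act as an external field. The covariances are then bounded entrywise by the two-point function with zero boundary values and no field, and hence by $G$ on a large torus.

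In case (c) we bound the covariance of $\nu_{s,u}$ conditioned on $S=a$, where $S=\sum_x\varphi(x)$. Adding a constant to $u$ does not change the conditioned measure, so we may assume that $S$ has mean $a$. Let $f$ be a unit vector of mean zero, and let $S'$ be $S$ centred and normalised to variance one. Write $(f,\varphi)=c_1+c_2S'+\sigma T$, where $T$ is centred, has variance one and is uncorrelated with $S'$. Then $\sigma^2\leq\chi$, and $(T,S')$ has an isotropic log-concave density $p$ on $\R^2$. Such a density satisfies $p\geq c$ on a disc of radius $c$ about $0$, and $p(w)\leq Ce^{-c|w|}$, with universal constants \cite[Section~5]{LV}. Hence $\E[T^2\mid S'=0]\lesssim1$, and the conditional variance of $(f,\varphi)$ is $O(\chi)$.
\end{proof}

\subsection{Finite-size bound}

Let $\varnothing\neq B\subset D\subsetneq\Lambda$. Write $A_D$ for the restriction of the matrix $A$ to $D$, and $C_D=A_D^{-1}$. Let $\avg\cdot_{D,B}$ be the expectation on $\R^D$ with density proportional to
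\[
\exp\Big[-\frac12(\varphi,A_D\varphi)-\sum_{x\in B}V(\varphi(x))\Big],
\]
and let $G_{D,B}$ be its two-point function. By the Griffiths inequality, $G_{D,D}\leq G_{D,B}\leq C_D$ entrywise.

Let $f$ be equal to $1$ on $B$, harmonic on $D\setminus B$, and zero outside $D$. The equilibrium measure $\rho=A_Df$ is nonnegative and supported on $B$. Its mass is the capacity $\cc=(\rho,f)=(\rho,C_D\rho)$. Define
\begin{equation}
X=(\rho,\varphi)/\sqrt{\cc},\qquad \eta=\varphi-Xf/\sqrt{\cc}.
\end{equation}
Under the Gaussian measure with covariance $C_D$, the variable $X$ is standard and independent of $\eta$, and $\eta$ has covariance $C_D-1/\cc$ on $B$. Under $\avg\cdot_{D,B}$, the density of $X$ is therefore proportional to $e^{-x^2/2}z(x/\sqrt\cc)$, where
\begin{equation}\label{e:z}
z(h)=\E\exp\Big[-\sum_{x\in B}V(\eta(x)+h)\Big]
\end{equation}
and $\E$ is the Gaussian expectation. The function $z$ is even, positive and vanishes at infinity. It is log-concave by Pr\'ekopa's theorem. The \emph{half-width} of such a function is the number $r>0$ with $z(r)=z(0)/2$.

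\begin{lemma}\label{lem:1d}
Let $z$ be even, positive and log-concave, with half-width $r$. The probability density proportional to $z$ has variance $\approx r^2$. The one proportional to $e^{-x^2/2}z(x)$ has variance at most $1-ce^{-2r^2}$, with $c>0$ universal.
\end{lemma}

\begin{proof}
We have $z(0)/2\leq z\leq z(0)$ on $[-r,r]$, and $z(x)\leq z(0)2^{-|x|/r}$ outside. So $\int z\approx rz(0)$ and $\int x^2z\approx r^3z(0)$. Next, since $xz'(x)\leq0$,
\[
\int(1-x^2)e^{-x^2/2}z\,dx=-\int xe^{-x^2/2}z'\,dx\geq re^{-2r^2}(z(r)-z(2r))\geq\tfrac14re^{-2r^2}z(0).
\]
Divide by $\int e^{-x^2/2}z\lesssim rz(0)$.
\end{proof}

\begin{proposition}\label{prop:SL}
For all $B\subset D$ as above,
\begin{equation}\label{e:SL}
\chi\leq\frac{\max_{x\in D}(G_{D,B}\one)(x)}{1-\avg{X^2}_{D,B}}.
\end{equation}
\end{proposition}

\begin{proof}
Write $G'=G_{D,B}$ and $S=\sum_{y\in\Lambda}\varphi(y)$. Let $\omega$ be the restriction of $\varphi$ to $D^c$, and let $J=(-A_{xy})_{x\in D,y\in D^c}$. The entries of $J$ are nonnegative, and $J\one=A_D\one$ because $A\one=0$.

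Given $\omega$, the field in $D$ has the law $\avg\cdot_{D,D}$ tilted by the external field $J\omega$. By the DSS and Griffiths inequalities, its covariance is at most $G'$ entrywise. Hence, for $x\in D$, the function $(G'J\omega)(x)-\E_\nu[\varphi(x)\mid\omega]$ is increasing in $\omega$. By the FKG inequality it is nonnegatively correlated with $S$. Since $\cov_\nu(\varphi(y),S)=\chi$ for every $y$,
\begin{align*}
\chi&=\E_\nu\cov(\varphi(x),S\mid\omega)+\cov_\nu\big(\E_\nu[\varphi(x)\mid\omega],S\big)\\
&\leq(G'\one)(x)+(G'A_D\one)(x)\,\chi .
\end{align*}
Average over $x$ with the weights $\rho(x)/\cc$. It remains to show that $(\rho,G'A_D\one)=\cc\avg{X^2}_{D,B}$.

Integrate by parts in the direction $\one-f$. This direction vanishes on $B$, so neither the potential nor $(\rho,\varphi)$ varies along it. Thus $\avg{(\rho,\varphi)(\one-f,A_D\varphi)}_{D,B}=0$, which says that $(\rho,G'A_D\one)=(\rho,G'\rho)=\cc\avg{X^2}_{D,B}$. The denominator in \eqref{e:SL} is positive by Lemma~\ref{lem:1d}.
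\end{proof}

\subsection{Susceptibility estimate}\label{sec:chi}

For an integer $R\geq1$ let $B_R=\{0,\dots,R-1\}^2$ and $D_R=\{-R,\dots,2R-1\}^2$. Write $|x|_+=\max(|x|_\infty,1)$. We call a centred Gaussian field $\eta$ on $B_R$ \emph{logarithmic} if
\begin{equation}\label{e:log}
\big|\E[\eta(x)\eta(y)]-\log(R/|x-y|_+)\big|\leq C_0\qquad(x,y\in B_R).
\end{equation}
Here $C_0$ is a fixed universal constant, large enough to cover the fields in Lemma~\ref{lem:green}. For real $R\geq1$ put $q_R=1+\log R$ and
\begin{equation}\label{e:cZ}
\cZ(R)=\begin{cases}
R^{2+2b^2}\,(1-b+q_R^{-1/2})&(b\leq1),\\[2pt]
R^{4b}\,q_R^{-3b/2}\,(b-1+q_R^{-1/2})^{-2}&(b\geq1).
\end{cases}
\end{equation}
The following proposition is proved in Section~\ref{sec:Z}.

\begin{proposition}\label{prop:Z}
For every $\delta>0$ there is $K$ such that, for all $b>0$, all $R$ and every logarithmic field $\eta$ on $B_R$,
\[
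\P\Big(\Big|\log\sum_{x\in B_R}e^{2b\eta(x)}-\log\cZ(R)\Big|>K(1+b)\Big)\leq\delta .
\]
\end{proposition}

Differentiating \eqref{e:cZ} gives
\begin{equation}\label{e:growth}
1+b\leq\frac{d\log\cZ(R)}{d\log R}\leq4(1+b).
\end{equation}
If $g\leq e^{-b}$, then \eqref{e:xi} gives $q-2\leq4\log\xi\lesssim q$. So $\xi\gtrsim1$, and $q_\xi\approx q$ when $\xi\geq1$. Comparing \eqref{e:xi} with \eqref{e:cZ} then shows
\begin{equation}\label{e:match}
\log(g\cZ(\xi))=O(1+b)\qquad(g\leq e^{-b},\ \xi\geq1).
\end{equation}
For $b\leq1/2$ and $g\leq e^{-b}$ we simply have $\cZ(R)\approx R^{2+2b^2}$ and $g\approx\xi^{-2-2b^2}$.

\begin{lemma}\label{lem:width}
There is a universal $c_0\in(0,1)$ with the following property. Let $g\leq e^{-b}$ and $1\leq R\leq c_0\hat b\xi$. Let $\eta$ be a logarithmic field on $B=B_R$, or the free field of mean zero on the torus $B$ of side $R$. Then the function \eqref{e:z} satisfies $z(0)\geq4/5$ and has half-width
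\[
r\approx\hat b^{-1}\log(\hat b\xi/R).
\]
\end{lemma}

\begin{proof}
Let $Z_\pm=\sum_{x\in B}e^{\pm2b\eta(x)}$. For a universal $K$, with probability at least $9/10$ both $Z_+$ and $Z_-$ are within a factor $e^{K(1+b)}$ of $\cZ(R)$. For $B_R$ this is Proposition~\ref{prop:Z}. For the torus, cover it by four boxes of side $\lceil R/2\rceil$ and use Lemma~\ref{lem:green} and \eqref{e:growth}.

Put $\theta=\log(b^2/(g\cZ(R)))$. On the above event, for $h\geq0$,
\[
\tfrac18e^{2bh-\theta-K(1+b)}\leq\sum_{x\in B}V(\eta(x)+h)\leq\tfrac14e^{2bh-\theta+K(1+b)}.
\]
If $\theta/(1+b)$ exceeds a large constant, it follows that $z(\theta/(4b))\geq4/5$ and $z(\theta/b)\leq1/5$. Since $z\leq1$ and $z$ decreases on $[0,\infty)$, we get $z(0)\geq4/5$ and $\theta/(4b)\leq r\leq\theta/b$.

For $b\geq1/2$, \eqref{e:growth} and \eqref{e:match} give $\theta\approx b\log(\xi/R)$ once $\xi/R$ is large. For $b\leq1/2$ we have $\theta=(2+2b^2)\log(b\xi/R)+O(1)$, because $b^2\log b$ is bounded. In both cases the claim follows by taking $c_0$ small.
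\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chi}]
\emph{Step 1: one site.}
The half-width $r_0$ of $e^{-V}$ solves $\sinh(br_0)=b\sqrt{2\log2/g}$. So $r_0\approx b^{-1}\log(1+b/\sqrt g)$. This decreases in $g$, and it is $\approx1$ at $g=e^{-b}$.

Take $B=D=\{0\}$. Then $\varphi(0)$ has density proportional to $e^{-h^2/\pi-V(h)}$, whose half-width is $\approx\min(1,r_0)$. Lemma~\ref{lem:1d} and the Griffiths inequality give $\chi\geq G_{D,D}(0,0)\approx\min(1,r_0)^2$.

If $g>e^{-b}$, then $r_0\approx\xi\lesssim1$. Lemma~\ref{lem:1d} gives $1-\avg{X^2}_{D,B}\gtrsim1$, and \eqref{e:SL} gives $\chi\lesssim r_0^2$. Hence $\chi\approx\xi^2$, as claimed in this case. From now on $g\leq e^{-b}$, and we have shown that $\chi\gtrsim1$.

\medskip
\emph{Step 2: $N\leq c_0\hat b\xi$.}
Write $\varphi=h+\eta$, with $h$ constant and $\eta$ of mean zero. Under $\nu$, the density of $h$ is proportional to the function $z$ of Lemma~\ref{lem:width} for the torus. Since $\chi=N^2\var(h)$, Lemmas~\ref{lem:1d} and~\ref{lem:width} give $\chi\approx(N/\hat b)^2\log^2(\hat b\xi/N)$, as claimed.

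It remains to prove that $\chi\approx\xi^2$ when $N>c_0\hat b\xi$.

\medskip
\emph{Step 3: $N>c_0\hat b\xi$ and $b\geq1/2$.}
Suppose first that $\xi\geq8/c_0$. Let $R=\lfloor c_0\xi/8\rfloor$, $B=B_R$ and $D=D_R$. Then $R\approx\xi$ and $4R\leq N$, so $D$ embeds in the torus. By Lemma~\ref{lem:green}, $\cc\approx1$ and the field $\eta$ in \eqref{e:z} is logarithmic. By Lemma~\ref{lem:width}, $z$ has half-width $O(1)$. So $1-\avg{X^2}_{D,B}\gtrsim1$ by Lemma~\ref{lem:1d}, and \eqref{e:SL} gives $\chi\lesssim\max_x(C_D\one)(x)\lesssim\xi^2$.

For the lower bound let $\zeta_B$ and $\zeta_D$ be centred Gaussian fields with covariances $C_B$ and $C_D$. On $B$, the field $\zeta_D$ is distributed as $\zeta_B+\psi$ with $\psi$ independent of $\zeta_B$. The function $\psi\mapsto\E e^{-\sum_BV(\zeta_B+\psi)}$ is even and log-concave, so it is largest at $0$. By Lemma~\ref{lem:width} applied to $\zeta_D$,
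\[
\E e^{-\sum_BV(\zeta_B)}\geq\E e^{-\sum_BV(\zeta_D)}\geq4/5 .
\]
Thus $\avg\cdot_{B,B}$ has density at most $5/4$ with respect to the law of $\zeta_B$. With $\sigma^2=(\one,C_B\one)\gtrsim R^4$, it therefore gives probability at most $1/2$ to the event $|\sum_B\varphi|\leq\sigma/2$. By the Griffiths inequality,
\[
\chi\geq R^{-2}(\one,G_{B,B}\one)\geq\sigma^2/(8R^2)\gtrsim\xi^2 .
\]

If $\xi<8/c_0$, then $\xi\approx1$ and the lower bound comes from Step~1. For the upper bound, decrease $g$ until $\xi=8/c_0$. This increases $\chi$, and Step~2 or the case just treated gives $\chi\lesssim1$.

\medskip
\emph{Step 4: $N>c_0\hat b\xi$ and $b\leq1/2$, upper bound.}
For small $b$ the potential must be treated through its curvature. We use the Brascamp--Lieb inequality here and the Cram\'er--Rao inequality in Step~5, as \cite{ABHZ} does for the hierarchical model.

Let $R=\lfloor\min(N,\xi)/4\rfloor$. If $R=0$, then $b\xi\lesssim1$, and $V''\geq g$ gives $\chi\leq1/g\approx\xi^{2+2b^2}\lesssim\xi^2$. Assume $R\geq1$, so that $R\gtrsim b\xi$. Let $B=B_R$, $D=D_R$ and $\avg\cdot=\avg\cdot_{D,B}$. Define
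\[
w(x)=g\cosh(2b\varphi(x))1_B(x),\qquad M=\sum_xw(x),\qquad I=(w,C_Dw),\qquad \kappa=gR^{2+2b^2}\lesssim1 .
\]
For $s\in\R$ and any $v$ we have $\sum_xw(x)v(x)^2\geq2s(w,v)-s^2M$. Using $(\rho,C_Dw)=(f,w)=M$, we obtain
\begin{align*}
(\rho,(A_D+w)^{-1}\rho)&=\sup_v\Big[2(\rho,v)-(v,A_Dv)-\sum_xw(x)v(x)^2\Big]\\
&\leq(\rho-sw,C_D(\rho-sw))+s^2M=\cc-2sM+s^2(I+M).
\end{align*}
Apply the Brascamp--Lieb inequality to $(\rho,\varphi)$ and optimise over deterministic $s$. This gives
\begin{equation}\label{e:BL}
\cc\,(1-\avg{X^2})\geq\frac{\avg M^2}{\avg M+\avg I}.
\end{equation}
By \eqref{e:subG} and Lemma~\ref{lem:green}, for $x,y\in B$,
\[
\avg{w(x)}\lesssim gR^{2b^2},\qquad\avg{w(x)w(y)}\lesssim g^2R^{4b^2}(R/|x-y|_+)^{4b^2}.
\]
Since $4b^2\leq1$, it follows that $\avg M\lesssim\kappa$ and $\avg I\lesssim\kappa^2$.

To bound $\avg M$ from below, shift the Gaussian field by $2bC_D(x,\cdot)$. Jensen's inequality and $\avg{\sinh(2b\varphi(y))}=0$ give
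\begin{align*}
\avg{e^{2b\varphi(x)}}&=e^{2b^2C_D(x,x)}\Big\langle\exp\Big[-\sum_{y\in B}\big(V(\varphi(y)+2bC_D(x,y))-V(\varphi(y))\big)\Big]\Big\rangle\\
&\geq e^{2b^2C_D(x,x)}\exp\Big[-\sum_{y\in B}\avg{w(y)}\frac{\cosh(4b^2C_D(x,y))-1}{4b^2}\Big].
\end{align*}
The fraction is at most $C_D(x,y)^2e^{C_D(x,y)}$, whose sum over $y\in B$ is $O(R^2)$. So the last exponent is $O(\kappa)=O(1)$, and $\avg M\gtrsim\kappa$. Now \eqref{e:BL} gives $1-\avg{X^2}\gtrsim\kappa$. By \eqref{e:SL},
\[
\chi\lesssim R^2/\kappa=g^{-1}R^{-2b^2}\lesssim g^{-1}(b\xi)^{-2b^2}\lesssim\xi^2 .
\]

\emph{Step 5: $N>c_0\hat b\xi$ and $b\leq1/2$, lower bound.}
Add the mass term $\frac12\xi^{-2}(\varphi,\varphi)$ to the action. Call the new action $H$, its expectation $\avg\cdot$, and its susceptibility $\chi'$. Then $\chi'\leq\chi$. Let $S=\sum_x\varphi(x)$ and $\partial=\sum_x\partial_{\varphi(x)}$. Integration by parts gives $\avg{S\,\partial H}=N^2$ and $\avg{(\partial H)^2}=\avg{\partial^2H}$. Since $\avg{S^2}=N^2\chi'$, the Cauchy--Schwarz inequality and \eqref{e:subG} give
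\[
1/\chi'\leq\xi^{-2}+g\avg{\cosh(2b\varphi(0))}\leq\xi^{-2}+g\exp\big[2b^2(A+\xi^{-2})^{-1}(0,0)\big].
\]
By Lemma~\ref{lem:green} and $b\xi\lesssim N$, the exponential is $O(\xi^{2b^2})$. Hence $1/\chi\lesssim\xi^{-2}$.
\end{proof}

\section{Partition function of a logarithmic field}\label{sec:Z}

This section proves Proposition~\ref{prop:Z}. The upper bound is a fractional moment estimate on a tree, in the spirit of \cite{HS}. The lower bound is a second moment estimate with a linear barrier, as in \cite{BDZ}. The comparison with a general field follows \cite{BZ}. Log-concavity then turns a bound that holds with positive probability into tightness.

Write $\beta=2b$. Until the last step of the proof we assume $\beta\leq5/2$.

\subsection{Barrier estimates}

Let $W$ be a standard Brownian motion, started at $s>0$ under $\Eg_s$, and let $\mathcal P_t=\{\min_{[0,t]}W>0\}$. For $\vartheta\in[-1,2]$ and $t\geq0$ put $\Psi_t(s)=\Eg_s[e^{\vartheta W_t};\mathcal P_t]$ and
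\[
\psi_t=\begin{cases}
e^{\vartheta^2t/2}\,(\vartheta+(1+t)^{-1/2})&(\vartheta\geq0),\\
(1+t)^{-3/2}\,(|\vartheta|+(1+t)^{-1/2})^{-2}&(\vartheta\leq0).
\end{cases}
\]

\begin{lemma}\label{lem:BM}
$\Psi_t(1)\approx\psi_t$ and $\Psi_t(s)\lesssim(1+s)e^{\vartheta_+s}\psi_t$, where $\vartheta_+=\max(\vartheta,0)$.
\end{lemma}

\begin{proof}
The case $t\leq1$ is immediate, so let $t\geq1$. By reflection, the density of $W_t$ on $\mathcal P_t$ at $v>0$ is
\[
(2\pi t)^{-1/2}e^{-(v-s)^2/2t}(1-e^{-2sv/t})\approx t^{-1/2}e^{-(v-s)^2/2t}\min(1,sv/t).
\]
For $\vartheta\geq0$, completing the square gives
\[
\Psi_t(s)\approx e^{\vartheta s+\vartheta^2t/2}\,\E\min\big(1,\,s(s+\vartheta t+\sqrt t\,\mathcal N)_+/t\big),
\]
with $\mathcal N$ standard normal. The expectation is $O(s(\vartheta+t^{-1/2}))$, because $\min(1,s^2/t)\leq s/\sqrt t$. For $s=1$ the event $\mathcal N\geq1$ gives the matching lower bound.

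For $\vartheta\leq0$ we have both $\Psi_t(s)\leq\Eg_s[1_{\mathcal P_t}]\lesssim st^{-1/2}$ and $\Psi_t(s)\lesssim st^{-3/2}\int_0^\infty ve^{\vartheta v}dv$. So $\Psi_t(s)\lesssim st^{-3/2}\min(t,\vartheta^{-2})\approx s\psi_t$. For $s=1$ the range $v\leq\min(\sqrt t,1/|\vartheta|)$ gives the matching lower bound.
\end{proof}

Fix a real number $n\geq n_0$, where $n_0$ is a large universal constant, and set
\[
\lambda=\begin{cases}2&(\beta\leq2),\\2-\frac{3\log n}{4n}&(\beta>2),\end{cases}
\qquad\vartheta=\lambda-\beta,\qquad\alpha=2-\frac{\lambda^2}2 .
\]
We take $n_0$ so large that $\lambda\geq31/16$. For $0\leq t\leq n$ define
\[
y_t=e^{\alpha t}\psi_t,\qquad\omega_t=e^{\alpha t}(1+t)^{-3/2}.
\]
If $\beta\leq2$, then $\alpha=0$ and $\vartheta=2(1-b)\geq0$. If $\beta>2$, then $\vartheta<0$, $e^{\alpha n}\approx n^{3/2}$, and $|\vartheta|+n^{-1/2}\approx b-1+n^{-1/2}$. In both cases
\begin{equation}\label{e:yZ}
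e^{\beta\lambda n}y_n\approx\cZ(e^n).
\end{equation}
Let $U$ be a Brownian motion with drift $\lambda$ started at $s$. For a function $F$ of the path on $[0,t]$, Girsanov's formula reads
\begin{equation}\label{e:Gir}
\E F(U)=e^{(\alpha-2)t}\,\Eg_s[e^{\lambda(W_t-s)}F(W)].
\end{equation}
With Lemma~\ref{lem:BM} this gives
\begin{equation}\label{e:first}
\E\big[e^{-\beta U_t};\,\min\nolimits_{[0,t]}U>0\big]\lesssim e^{-2t}y_t\,(1+s)e^{(\vartheta_+-\lambda)s},
\end{equation}
and for $s=1$ the left-hand side is $\approx e^{-2t}y_t$.

\begin{lemma}\label{lem:sum}
For $0\leq t\leq n$ and $p\in\{3/4,2\}$,
\begin{gather}
\omega_t\big(e^{\vartheta_+^2t/2}y_{n-t}\big)^p\lesssim y_n^p\,(1+\min(t,n-t))^{-9/8},\label{e:sum}\\
\Eg_1\big[(1+W_t)^2e^{(2\vartheta_+-\lambda)W_t};\mathcal P_t\big]\lesssim(1+t)^{-3/2}e^{\vartheta_+^2t}.\label{e:weight}
\end{gather}
\end{lemma}

\begin{proof}
Let $d=\frac{1+n}{(1+t)(1+n-t)}$, so that $d\leq2/(1+\min(t,n-t))$. If $\beta\leq2$, then $e^{\vartheta^2t/2}y_{n-t}\leq y_n(\frac{1+n}{1+n-t})^{1/2}$. The left-hand side of \eqref{e:sum} is then at most $y_n^pd^{3/2}$.

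If $\beta>2$, then $\omega_t\lesssim1$ on $[0,n]$, since $\log\omega_t$ is convex and $\omega_0\approx\omega_n\approx1$. Moreover $y_{n-t}\lesssim\omega_{n-t}y_n$ and $\omega_t\omega_{n-t}\approx d^{3/2}$. The left-hand side of \eqref{e:sum} is therefore $\lesssim y_n^p(\omega_t\omega_{n-t})^{3/4}\approx y_n^pd^{9/8}$.

For \eqref{e:weight}, suppose first that $\vartheta\leq1/2$. Then $2\vartheta_+-\lambda\leq-1$, the integrand is $O(e^{-W_t/2})$, and Lemma~\ref{lem:BM} with exponent $-1/2$ applies. If $\vartheta>1/2$, then $2\vartheta-\lambda\leq\vartheta$ and the integrand is $O(e^{5\vartheta W_t/4})$. Its expectation is $O(e^{25\vartheta^2t/32})$, which suffices.
\end{proof}

\subsection{Upper bound on a tree}

Let $n=k\log2$ with $k$ an integer. Consider the tree of dyadic squares of $B_{2^k}$, and give each edge length $\log2$. Its leaves are the points of $B_{2^k}$ and lie at height $n$. Let $X$ start from $0$ at the root and move as an independent Brownian motion along each edge. Its values at the leaves satisfy
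\begin{equation}\label{e:treecov}
\var X(x)=n,\qquad\cov(X(x),X(y))\leq n-\log|x-y|_+ .
\end{equation}

\begin{lemma}\label{lem:upper}
$\E\big[\big(\sum_xe^{\beta X(x)}\big)^{3/4}\big]\lesssim\cZ(e^n)^{3/4}$.
\end{lemma}

\begin{proof}
For a point $v$ of the metric tree at height $t_v$, let $U(v)=\lambda t_v-X(v)$. By \eqref{e:yZ} we must show that $Y=\sum_xe^{-\beta U(x)}$ satisfies $\E Y^{3/4}\lesssim y_n^{3/4}$.

For an integer $j\geq0$ let $\mathcal L_j$ be the set of points at which $U$ reaches $-j$ for the first time along the path from the root. In particular $\mathcal L_0$ is the root. For $v\in\mathcal L_j$ let $Y_v$ be the sum of $e^{-\beta U(x)}$ over the leaves $x$ above $v$ for which $U>-j-1$ between $v$ and $x$. The minimum of $U$ on the path to any leaf lies in some interval $(-j-1,-j]$. Hence $Y\leq\sum_j\sum_{v\in\mathcal L_j}Y_v$, and the same holds for the powers $3/4$.

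There are at most $e^{2(n-t_v)}$ leaves above $v$. By the strong Markov property on the edge of $v$ and \eqref{e:first} with $s=1$, the conditional expectation of $Y_v$ given the path up to $v$ is $O(e^{\beta j}y_{n-t_v})$.

There are at most $4e^{2t}$ points at height $t$. For $j\geq1$, the first passage time to $-j$ along a fixed path has density
\[
\frac j{\sqrt{2\pi t^3}}\,e^{-(j+\lambda t)^2/2t}\lesssim je^{-\lambda j}e^{-2t}\omega_t .
\]
By the conditional Jensen inequality,
\[
\E Y^{3/4}\lesssim y_n^{3/4}+\sum_{j\geq1}je^{-(\lambda-3\beta/4)j}\int_0^n\omega_t\,y_{n-t}^{3/4}\,dt .
\]
We have $\lambda-3\beta/4\geq1/16$, and the integral is $O(y_n^{3/4})$ by \eqref{e:sum}.
\end{proof}

\subsection{Lower bound for a field with finite-range increments}

Now let $n=\log R$ with $R$ an integer. The kernel $k(z)=(1-|z_1|)_+(1-|z_2|)_+$ is positive definite. Let $(X_t(x))_{t\leq n,\,x\in B_R}$ be the centred Gaussian process with independent increments in $t$ and
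\[
\E[X_t(x)X_t(y)]=\int_0^tk(e^{s-n}(x-y))\,ds .
\]
Each $X_\cdot(x)$ is a Brownian motion. Let $\tau=\tau(x,y)=n-\log|x-y|_+$. After time $\tau$ the increments at $x$ and at $y$ are independent. Since $k(z)\geq1-2|z|_\infty$,
\begin{equation}\label{e:frcov}
\var X_n(x)=n,\qquad\cov(X_n(x),X_n(y))\geq n-\log|x-y|_+-2 .
\end{equation}

\begin{lemma}\label{lem:lower}
There is a universal $c>0$ such that $\P\big(\sum_xe^{\beta X_n(x)}\geq c\cZ(R)\big)\geq c$.
\end{lemma}

\begin{proof}
Let $U_t(x)=1+\lambda t-X_t(x)$ and $I_x=e^{-\beta U_n(x)}1\{\min_{[0,n]}U(x)>0\}$. By \eqref{e:first}, $\E\sum_xI_x\approx y_n$.

Let $\mathcal F_t$ be the filtration of $X$. Given $\mathcal F_\tau$, the variables $I_x$ and $I_y$ are independent, and their conditional expectations have the same law. By the Cauchy--Schwarz inequality, followed by \eqref{e:first} and \eqref{e:Gir},
\begin{align*}
\E[I_xI_y]&\leq\E\big[\E[I_x\mid\mathcal F_\tau]^2\big]\\
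&\lesssim e^{-4(n-\tau)}y_{n-\tau}^2\,e^{(\alpha-2)\tau}\,\Eg_1\big[(1+W_\tau)^2e^{(2\vartheta_+-\lambda)W_\tau};\mathcal P_\tau\big].
\end{align*}
By Lemma~\ref{lem:sum}, this is $\lesssim e^{-2n}e^{-2(n-\tau)}y_n^2(1+\min(\tau,n-\tau))^{-9/8}$.

For each $x$ and each integer $j$, the number of $y$ with $\tau(x,y)\in[j,j+1)$ is $O(e^{2(n-j)})$. Hence $\E(\sum_xI_x)^2\lesssim y_n^2$. The Paley--Zygmund inequality gives $\sum_xI_x\gtrsim y_n$ with probability bounded below. Finally $\sum_xe^{\beta X_n(x)}\geq e^{\beta\lambda n}\sum_xI_x$, and \eqref{e:yZ} applies.
\end{proof}

\subsection{Comparison and tightness}

We use Kahane's form of Slepian's inequality \cite{Kahane}. If two centred Gaussian vectors $\zeta,\zeta'$ have equal variances and $\cov(\zeta)\leq\cov(\zeta')$ entrywise, then
\begin{equation}\label{e:Kahane}
\E\exp\Big[-s\sum_xe^{\beta\zeta(x)}\Big]\leq\E\exp\Big[-s\sum_xe^{\beta\zeta'(x)}\Big]\qquad(s>0),
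\end{equation}
because the function being averaged has nonnegative mixed second derivatives.

\begin{proof}[Proof of Proposition~\ref{prop:Z}]
First let $\beta\leq5/2$. Put $Z=\sum_xe^{\beta\eta(x)}$ and
\[
\Phi(h)=\E\exp[-e^hZ/\cZ(R)].
\]
Let $M\geq e^{n_0}$ be a large integer depending only on $C_0$. Let $\mathcal N$ be a standard normal variable independent of everything else. By \eqref{e:growth}, changing $R$ by a bounded factor changes $\cZ(R)$ by a bounded factor.

\medskip
\emph{Upper tail.}
Take the tree with $MR\leq2^k<2MR$. For $x\in B_R$ define $\sigma_x>0$ by $\sigma_x^2=k\log2-\var\eta(x)$, which is at least $\log M-C_0$. By \eqref{e:log} and \eqref{e:treecov}, for $M$ large \eqref{e:Kahane} applies with $\zeta(x)=X(Mx)$ and $\zeta'(x)=\eta(x)+\sigma_x\mathcal N$. On the event $\mathcal N\geq0$ we have $\zeta'\geq\eta$. Using $1-e^{-v}\leq v^{3/4}$ and Lemma~\ref{lem:upper}, we get
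\begin{equation}\label{e:up}
1-\Phi(h)\leq2\,\E\Big[\Big(\frac{e^h}{\cZ(R)}\sum_{x\in B_R}e^{\beta X(Mx)}\Big)^{3/4}\Big]\lesssim e^{3h/4}.
\end{equation}

\emph{Lower tail.}
We claim that $\Phi(0)\leq1-c_1$ for a universal $c_1\in(0,1)$. If $R<M^2$, then $\cZ(R)\approx1$ and $Z\geq1$ with probability at least $1/2$, so the claim holds.

Otherwise let $R'=\lfloor R/M\rfloor$ and $n=\log R'$, and let $X_n$ be the field of Lemma~\ref{lem:lower} on $B_{R'}$. For $x\in B_{R'}$ define $\sigma_x>0$ by $\sigma_x^2=\var\eta(Mx)-n$, which is at least $\log M-C_0$. By \eqref{e:log} and \eqref{e:frcov}, for $M$ large \eqref{e:Kahane} applies with $\zeta(x)=\eta(Mx)$ and $\zeta'(x)=X_n(x)+\sigma_x\mathcal N$. We have $Z\geq\sum_xe^{\beta\zeta(x)}$. By Lemma~\ref{lem:lower}, $\sum_xe^{\beta\zeta'(x)}\gtrsim\cZ(R)$ with probability bounded below. This proves the claim.

The function $(h,\eta)\mapsto e^hZ$ is jointly convex, so $\Phi$ is log-concave by Pr\'ekopa's theorem. By \eqref{e:up} there is a universal $h_1>0$ with $\Phi(-h_1)\geq1-c_1/2$. Concavity of $\log\Phi$ then gives
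\[
\Phi(h)\leq\Big(\frac{1-c_1}{1-c_1/2}\Big)^{h/h_1}\qquad(h\geq0).
\]
Since $\P(Z\leq e^{-h}\cZ(R))\leq e\,\Phi(h)$ and $\P(Z\geq e^h\cZ(R))\leq2(1-\Phi(-h))$, the proposition holds for $\beta\leq5/2$.

\medskip
\emph{The case $\beta>5/2$.}
Let $m_R=2\log R-\frac34\log q_R$ and $\Gamma(\beta)=\log\sum_xe^{\beta(\eta(x)-m_R)}$. For $\beta\geq9/4$ we have $\log\cZ(R)=\beta m_R+O(\beta)$. By the first part, there is $K=K(\delta)$ such that $|\Gamma(9/4)|\leq K$ and $|\Gamma(5/2)|\leq K$ with probability at least $1-\delta$. The function $\Gamma$ is convex and $\Gamma(\beta)/\beta$ is nonincreasing. On this event, therefore, $-8K\beta\leq\Gamma(\beta)\leq K\beta$ for all $\beta\geq5/2$.
\end{proof}

\appendix
\section{Estimates for the free field}

We collect the standard lattice estimates used above. Recall that $\epsilon=1$ and $A=-\frac1{2\pi}\Delta$.

\begin{lemma}\label{lem:green}
Let $B=B_R$ and $D=D_R$. Then $C_D(x,y)=\log(R/|x-y|_+)+O(1)$ for $x,y\in B$, and
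\[
\max_x(C_D\one)(x)\lesssim R^2,\qquad(\one,C_B\one)\gtrsim R^4,\qquad\cc\approx1 .
\]
On the torus of side $N$, the free field of mean zero has covariance $\log(N/|x-y|_+)+O(1)$, with distances measured on the torus. For $\xi\gtrsim1$,
\[
(A+\xi^{-2})^{-1}(0,0)\leq\log\xi+O(1+\xi^2/N^2).
\]
\end{lemma}

\begin{proof}
Let $\mathsf a(x)=\frac2\pi\log|x|_++O(1)$ be the potential kernel of simple random walk. Then $C_D(x,y)=\frac\pi2(\E_x\mathsf a(S-y)-\mathsf a(x-y))$, where $S$ is the exit point from $D$ \cite[Theorem~4.4.4 and Proposition~4.6.2]{LL}. For $y\in B$ we have $|S-y|\approx R$, which gives the first claim.

The function $C_D\one$ is a multiple of the expected exit time from $D$, so it is $O(R^2)$. Next, $(\one,C_B\one)\geq(\one,v)^2/(v,A_Bv)$ for every $v\neq0$, and we take for $v$ the distance to $B^c$. The Dirichlet principle with the test function $(1-\operatorname{dist}(\cdot,B)/R)_+$ gives $\cc\lesssim1$. Averaging $1=\sum_yC_D(x,y)\rho(y)$ over $x\in B$ gives $\cc\gtrsim1$.

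For the torus, let $p_t$ be the heat kernel of $\Delta$ on $\Z^2$ and $p_t^N$ its periodisation. The two quantities in the statement are
\[
2\pi\int_0^\infty(p_t^N(x-y)-N^{-2})\,dt\qquad\text{and}\qquad2\pi\int_0^\infty e^{-2\pi t/\xi^2}p_t^N(0)\,dt .
\]
The local central limit theorem and the usual tail bounds \cite[Chapter~2]{LL} give the following, for $|x|_\infty\leq N/2$ and $T\geq|x|_+$:
\[
2\pi\int_0^{T^2}p_t(x)\,dt=\log\frac T{|x|_+}+O(1),\qquad0\leq p_t^N(x)-p_t(x)\lesssim N^{-2},\qquad p_t(0)\lesssim\frac1{1+t}.
\]
The Fourier representation gives $|p_t^N-N^{-2}|\lesssim N^{-2}e^{-ct/N^2}$ for $t\geq N^2$. Split the first integral at $t=N^2$ and the second at $t=\max(\xi^2,1)$.
\end{proof}

\end{document}
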